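\documentclass[a4paper,11pt]{article}

\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{fullpage}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corol}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}

\DeclareMathOperator{\OPT}{OPT}
\DeclareMathOperator{\WFA}{WFA}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\tow}{tow}

\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}

\begin{document}

\title{The Generalized Work Function Algorithm\\ and Sums of Online Problems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In the sum of $k$ online problems, each step brings one request for each problem, and at least one of them must be served. The generalized $k$-server problem is the sum of $k$ one-server problems. It was introduced as a test case for a general theory of online algorithms, with the generalized work function algorithm $\WFA_\lambda$ as the candidate solution. On general metrics, this algorithm has been shown to be competitive only for $k\le 2$.

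We give an offline combinatorial condition on a metrical service system, the absence of long \emph{ladders}, and prove two theorems about it. First, $\WFA_\lambda$ is competitive for every system that satisfies the condition. Its ratio is single exponential in the length of the longest ladder, and this dependence is necessary. Second, the condition is preserved by sums, and more generally by unions of requests, whereas bounded competitive ratios are not. It follows that for every $k$ and every $\lambda\in(0,1)$, $\WFA_\lambda$ is competitive for the generalized and the weighted $k$-server problems on all metric spaces, with a ratio depending only on $k$ and $\lambda$.
\end{abstract}

\section{Introduction}

A \emph{metrical service system}~\cite{MMS90,CL91}, or \emph{system} for short, is a metric space $(X,d)$ with a family of nonempty subsets of $X$, called requests. An online algorithm starts at a point $q_0$. At time $t$ it sees a request $R_t$, moves to a point $q_t\in R_t$, and pays $d(q_{t-1},q_t)$. Paging, the $k$-server problem and layered graph traversal can all be written in this form.

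Koutsoupias and Taylor~\cite{KT04} defined the \emph{sum} of systems $\cS_1,\dots,\cS_k$. Its space is $X_1\times\dots\times X_k$, where distances add over the coordinates. A request consists of one request $R^c$ of each $\cS_c$, and is satisfied by the points $x$ with $x_c\in R^c$ for at least one $c$. When every $R^c$ is a single point, the sum is the \emph{generalized $k$-server problem}. It contains the weighted $k$-server problem~\cite{FR94}, and on two lines it is known as the CNN problem.

Koutsoupias and Taylor hoped that understanding this simplest of sums would lead to a theory that does not treat each online problem separately. There is a natural algorithm for such a theory. The \emph{work function} $W_t(x)$ is the infimum cost of starting at $q_0$, serving $R_1,\dots,R_t$ and ending at $x$. For $\lambda\in(0,1)$, the \emph{generalized work function algorithm} $\WFA_\lambda$ moves to a point
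\begin{equation}\label{eq:wfa}
 q_t\in \operatorname*{argmin}_{x\in R_t}\ \big(W_t(x)+\lambda\, d(q_{t-1},x)\big),
\end{equation}
with ties broken arbitrarily.\footnote{As in~\cite{Sit14}, we assume that the minimum is attained. This is always so for generalized $k$-server: there $W_t$ is the minimum of finitely many functions $W_t(p)+d(p,\cdot)$ with $p\in R_t$, and one of these points $p$ is a minimizer.} We ask which property of a system makes this algorithm competitive, and whether that property survives taking sums.

\subsection{Previous Work}

\paragraph{The work function algorithm.}
For the $k$-server problem, the classical algorithm with $\lambda=1$ was shown to be $(2k-1)$-competitive by Koutsoupias and Papadimitriou~\cite{KP95}, and recently $k$-competitive by Coester, Koutsoupias and Zbysi\'nski~\cite{CKZ26}. If the requests are arbitrary sets of at most $w$ points, Burley~\cite{Bur96} proved that $\WFA_\lambda$ is $O(w2^w)$-competitive for a suitable $\lambda$. The optimal deterministic ratio for that problem is $\Theta(2^w)$~\cite{FFK98,CT26}. Each of these analyses is specific to its problem.

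\paragraph{Generalized $k$-server on uniform metrics.}
Bansal, Eli\'a\v{s}, Koumoutsos and Nederlof~\cite{BEKN18} obtained the first bounds for all $k$: ratios $O(k2^k)$ (deterministic) and $O(k^3\log k)$ (randomized) on uniform metrics, and $2^{2^{O(k)}}$ on weighted uniform metrics. The deterministic lower bounds for the two cases are $2^k-1$~\cite{KT04} and $2^{2^{\Omega(k)}}$~\cite{BEK17}. Following~\cite{BJS19,BMC25}, Hwang~\cite{Hwa26} determined the randomized ratios to be $\Theta(k\log k)$ and $2^{\Theta(k)}$, respectively.

\paragraph{Generalized $k$-server on general metrics.}
For $k=2$, Sitters and Stougie~\cite{SS06} gave a competitive algorithm. Sitters~\cite{Sit14} then proved the conjecture of~\cite{KT04} that $\WFA_\lambda$ is competitive for $k=2$, using an intricate potential function. His paper is the closest to ours. It outlines a possible approach to larger $k$ and leaves that case open. We know of no published bound depending only on $k$ for $k\ge3$, even on lines, and of no theorem that covers sums of a general class of systems.

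\subsection{Our Results}

For a finite request sequence $\sigma=R_1\cdots R_T$ and a point $x$, let $f_\sigma(x)$ be the cost of serving $\sigma$ by a closed \emph{tour} from $x$:
\[
 f_\sigma(x)=\inf\big\{d(x,y_1)+d(y_1,y_2)+\dots+d(y_T,x)\;:\; y_t\in R_t \text{ for all } t\big\}.
\]
For the empty sequence, $f_\sigma=0$. Throughout, $L$ and $g$ are positive integers.

\begin{definition}\label{def:ladder}
A \emph{$g$-ladder of length $n$} is a sequence of \emph{rungs} $(x_i,\sigma_i,\delta_i)$, $i=1,\dots,n$, with points $x_i$, request sequences $\sigma_i$ and \emph{scales} $0<\delta_1\le\dots\le\delta_n$, such that for every $i$,
\[
 f_{\sigma_i}(x_i)>g\,\delta_i \qquad\text{and}\qquad f_{\sigma_i}(x_j)\le\delta_i\quad\text{for all } j>i .
\]
A system is \emph{$(L,g)$-bounded} if it has no $g$-ladder of length more than $L$. It is \emph{bounded} if this holds for some $L$ and $g$.
\end{definition}

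So each $\sigma_i$ is expensive at $x_i$ and cheap at all later points. The definition involves only offline costs, and it does not restrict the size or the diameter of the space. Our first result is that it controls $\WFA_\lambda$.

\begin{theorem}\label{thm:wfa}
In every $(L,g)$-bounded system, for every $\lambda\in(0,1)$ and every request sequence,
\[
 \cost(\WFA_\lambda)\ \le\ \frac{2}{\lambda(1-\lambda)}\left(\frac{50g}{1-\lambda}\right)^{L+1}\cost(\OPT).
\]
\end{theorem}

The proof uses no potential function. It extracts a ladder directly from an expensive run of the algorithm. In the Appendix we note that no deterministic algorithm avoids the exponential dependence on $L$, and that on uniform metrics the theorem has a converse. On general metrics, the condition is sufficient but not necessary for competitiveness.

\vspace{2mm}

Next, we consider sums. Competitive ratios behave badly here: the sum of two $1$-competitive systems can have an arbitrarily large ratio (see the Appendix). Ladders behave well. The \emph{$k$-fold union} of a system has the same space, and its requests are all unions of $k$ original requests. Let $\tow_0(x)=x$ and $\tow_{n+1}(x)=2^{\tow_n(x)}$.

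\begin{theorem}\label{thm:closure}
\begin{enumerate}[(a)]
\item The $k$-fold union of an $(L,g)$-bounded system is $(L',g')$-bounded for some $L',g'\le\tow_{O(L)}(kg)$.
\item If $\cS_c$ is $(L_c,g)$-bounded for $c=1,\dots,k$, then the sum of $\cS_1,\dots,\cS_k$ is $(L',g')$-bounded for some $L',g'\le \tow_{O(L_1+\dots+L_k)}(g)$.
\end{enumerate}
\end{theorem}

The main tool is a Helly-type theorem for request sequences (Section~\ref{sec:helly}). It says that in a bounded system, if the requests are split into sufficiently many classes and deleting any one class makes the sequence cheap, then the whole sequence is cheap.

Together, the two theorems show that $\WFA_\lambda$ is competitive for everything built from bounded systems by finitely many sums and unions. Rescaling a metric does not affect boundedness, so the summands may carry arbitrary weights.

\vspace{2mm}

Finally, the one-server problem is $(2,3)$-bounded in every metric space. This gives the extension of Sitters' theorem to any number of servers.

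\begin{theorem}\label{thm:server}
For every $k$ and every $\lambda\in(0,1)$, $\WFA_\lambda$ is competitive for the generalized $k$-server problem on arbitrary metric spaces. There is no additive term, and the ratio is at most $\frac1\lambda\big(\frac{2}{1-\lambda}\big)^{\tow_{O(k)}(1)}$.
\end{theorem}

We have not tried to optimize the height of the tower.

\paragraph{Related notions.}
Definition~\ref{def:ladder} is a metric version of the triangular pattern of states and requests whose size is bounded in~\cite{BEKN18} by the rank method. For set systems, this pattern is a relative of the order property in model theory~\cite{She90}. Fabia\'nski et al.~\cite{FPST19} call it a semi-ladder, relate it to Helly properties, and show that bounded length is preserved by positive Boolean combinations. The scatter dimension of Abbasi et al.~\cite{ABB23} is a similar notion for balls at a single scale. Our setting differs in that a rung contains a whole sequence, served by a moving point, and that a ladder can span many scales. In particular, two sequences that are both cheap at $x$ can be arbitrarily expensive at $x$ once they are interleaved.

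\section{Basic properties of ladders}
\label{sec:prelim}

\paragraph{Notation and Preliminaries.}
We write $[n]=\{1,\dots,n\}$. Fix a sequence $\sigma=R_1\cdots R_T$. A \emph{window} is a nonempty set $I\subseteq[T]$ of consecutive times, and $\sigma_I$ is the corresponding part of $\sigma$. A \emph{walk} on $I$ is a map $\pi:I\to X$. Its length $\len(\pi)$ is the sum of $d(\pi(t),\pi(t+1))$ over all $t$ with $t,t+1\in I$. It \emph{serves} $I$ if $\pi(t)\in R_t$ for all $t\in I$.

\begin{observation}\label{obs:f}
\begin{enumerate}[(a)]
\item If $\sigma'$ is a subsequence of $\sigma$, then $f_{\sigma'}\le f_\sigma$.
\item $|f_\sigma(x)-f_\sigma(y)|\le 2d(x,y)$ for all $x,y$.
\item Let $\pi$ be a walk on $I$, and let $J_1,\dots,J_n\subseteq I$ be disjoint windows that cover every $t$ with $\pi(t)\notin R_t$. Then for every $u\in I$,
\[ f_{\sigma_I}(\pi(u))\le 2\len(\pi)+\sum_{i=1}^n f_{\sigma_{J_i}}(\pi(\min J_i)). \]
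\end{enumerate}
\end{observation}

Parts (a) and (b) are the triangle inequality, and we use them without comment. For (c), go from $\pi(u)$ to the start of $\pi$, follow $\pi$ while inserting a tour for $\sigma_{J_i}$ at time $\min J_i$, and return to $\pi(u)$.

\paragraph{Two examples.}
The \emph{product} of $\cS_1,\dots,\cS_k$ has the same space as their sum. Its requests are the sets $\{x: x_c\in R\}$, where $c\in[k]$ and $R$ is a request of $\cS_c$.

\begin{lemma}\label{lem:examples}
\begin{enumerate}[(a)]
\item A system whose requests have at most $w$ points is $(w+1,3)$-bounded.
\item If $\cS_c$ is $(L_c,g)$-bounded for each $c\in[k]$, then the product is $(\sum_c L_c,\,kg)$-bounded.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Suppose there is a $3$-ladder of length $w+2$. The sequence $\sigma_1$ is nonempty, and each of $x_2,\dots,x_{w+2}$ is within $\delta_1/2$ of some point of its first request. Hence $d(x_i,x_j)\le\delta_1$ for some $i<j$. Then $f_{\sigma_i}(x_i)\le\delta_i+2\delta_1\le3\delta_i$, a contradiction.

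(b) In the product, $f_\sigma(x)=\sum_c f_{\sigma^c}(x_c)$, where $\sigma^c$ consists of the requests to coordinate $c$. So each rung of a $kg$-ladder has a coordinate $c$ that contributes more than $g\delta_i$ to $f_{\sigma_i}(x_i)$. The rungs with the same $c$ project to a $g$-ladder of $\cS_c$, so there are at most $L_c$ of them.
\end{proof}

\paragraph{Moving ladders.}
We will build ladders from the last rung to the first, while passing to smaller and smaller windows. A \emph{moving ladder} on a window $I$ is a sequence of triples $(\rho_i,\sigma_i,\delta_i)$ such that each $\rho_i$ is a walk that serves $I$, and for every $u\in I$ the rungs $(\rho_i(u),\sigma_i,\delta_i)$ form a $g$-ladder. It restricts to a moving ladder on any subwindow. Observation~\ref{obs:f}(c) with $n=0$ gives the following way to extend it.

\begin{observation}\label{obs:extend}
Consider a moving ladder on $J$, a walk $\rho$ that serves a window $J'\subseteq J$, and $\delta>0$. Suppose that all scales of the ladder are at least $\delta$, that each of its walks has length at most $\delta/2$ on $J$, and that $f_{\sigma_J}(\rho(u))>g\delta$ for all $u\in J'$. Then putting $(\rho,\sigma_J,\delta)$ in front gives a moving ladder on $J'$.
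\end{observation}

\section{Work function algorithm for bounded systems}
\label{sec:wfa}

This section proves Theorem~\ref{thm:wfa}.

\paragraph{High-level idea.}
Each position of the algorithm is the endpoint of a nearly optimal offline walk. Because $\lambda<1$, this walk is also efficient locally: if it still has far to travel, then the coming requests are expensive at its current location. Such a walk can be used as a rung. If the algorithm pays much more than the lengths of these walks, we can find a window where the walks chosen so far barely move, while a new walk is forced to move. Each repetition of this step loses only a constant factor.

\paragraph{Amortized cost.}
We have $W_t(x)=\inf_{y\in R_t}(W_t(y)+d(y,x))$ and $\lambda<1$. So $q_t$ minimizes the expression in~\eqref{eq:wfa} over the whole space:
\begin{equation}\label{eq:min}
 W_t(q_t)+\lambda d(q_{t-1},q_t)\le W_t(x)+\lambda d(q_{t-1},x)\qquad\text{for all } x\in X.
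\end{equation}
In particular $W_t(q_t)\le W_t(x)+\lambda d(q_t,x)$ for all $x$, and this also holds for $t=0$. Define
\[ \nabla_t=W_t(q_t)+\lambda d(q_{t-1},q_t)-W_{t-1}(q_{t-1}). \]
This is the usual extended cost~\cite{CL91,Bur96,Sit14}, evaluated at the position of the algorithm. As $W_t\ge W_{t-1}$, the previous inequality at time $t-1$ gives $\nabla_t\ge0$. Let $\nabla(I)=\sum_{t\in I}\nabla_t$. By telescoping,
\begin{equation}\label{eq:telescope}
 \lambda\cdot\cost(\WFA_\lambda)\le\nabla([T]).
\end{equation}

For each $t$ with $\nabla_t>0$, fix points $\pi_t(0),\dots,\pi_t(t-1)$ with $\pi_t(0)=q_0$, $\pi_t(t-1)=q_{t-1}$ and $\pi_t(u)\in R_u$ for $1\le u<t$, that form a walk of length at most $W_{t-1}(q_{t-1})+\lambda\nabla_t$. For $0\le u\le t$ let
\[ \varphi_t(u)=\nabla_t+\sum_{u\le v<t-1}d(\pi_t(v),\pi_t(v+1)). \]
If $\nabla_t=0$, let $\varphi_t\equiv0$. In both cases $\varphi_t$ is nonincreasing.

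\begin{lemma}\label{lem:local}
If $\nabla_t>0$ and $0\le u<t$, then $f_{R_{u+1}\cdots R_t}(\pi_t(u))\ge(1-\lambda)\varphi_t(u)$.
\end{lemma}
\begin{proof}
Let $x=\pi_t(u)$ and $f=f_{R_{u+1}\cdots R_t}(x)$. Let $\ell_1$ and $\ell_2$ be the lengths of $\pi_t$ before and after time $u$. Then $W_t(x)\le \ell_1+f$ and $d(q_{t-1},x)\le \ell_2$. By the choice of $\pi_t$ and by~\eqref{eq:min},
\[ \ell_1+\ell_2+(1-\lambda)\nabla_t\ \le\ W_{t-1}(q_{t-1})+\nabla_t\ \le\ \ell_1+f+\lambda \ell_2 . \]
Hence $f\ge(1-\lambda)(\ell_2+\nabla_t)$.
\end{proof}

For a window $I$ let $D(I)=\max_{t\in I}\varphi_t(\min I)$, and let $D(\emptyset)=0$. Then $D$ is monotone under inclusion, and $\nabla_t\le D(I)$ for $t\in I$. Lemma~\ref{lem:local} with $u=0$ gives
\begin{equation}\label{eq:Dopt}
 (1-\lambda)D([T])\le f_\sigma(q_0)\le 2\cost(\OPT).
\end{equation}

\paragraph{Building the ladder.}
Let $\gamma=(1-\lambda)/(2g)<1/2$ and $a_\ell=(25/\gamma)^{L+1-\ell}$. Given a moving ladder, let $\tau(J)$ be the total length of its walks on a subwindow $J$. We call a moving ladder of length $\ell$ on $I$ \emph{good} if its scales are at least $\gamma D(I)$ and
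\[ \nabla(I)>0,\qquad \nabla(I)\ge a_\ell\cdot\max\{D(I),\tau(I)\}. \]

\begin{lemma}\label{lem:step}
If there is a good moving ladder of length $\ell\le L$, then there is one of length $\ell+1$.
\end{lemma}
\begin{proof}
Let $I$ be its window and let $b=5a_{\ell+1}\ge5$, so that $a_\ell=5b/\gamma\ge 2b$. Starting from $I$, repeatedly remove the shortest suffix $J$ with $\nabla(J)>bD(J)$, as long as one exists. The part $I_0$ that remains has $\nabla(I_0)\le bD(I)\le\nabla(I)/2$. Hence the removed pieces satisfy
\[ \sum_J\tau(J)\le\tau(I)\le\frac{\nabla(I)}{a_\ell}\le\frac{2}{a_\ell}\sum_J\nabla(J). \]
Fix a piece $J$ with $\tau(J)\le2\nabla(J)/a_\ell$. Every proper suffix $J'$ of $J$ has $\nabla(J')\le bD(J')$. Applying this to $J$ without its first time, we get
\begin{equation}\label{eq:piece}
 bD(J)<\nabla(J)\le(b+1)D(J),\qquad\text{and so}\qquad \tau(J)\le\frac{2(b+1)}{5b}\,\gamma D(J)\le\frac{\gamma D(J)}2 .
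\end{equation}
In particular $D(J)>0$.

Let $J^+$ be the shortest suffix of $J$ with $\nabla(J^+)\ge\nabla(J)/2$, and let $J^-=J\setminus J^+$. A single time contributes at most $D(J)<\nabla(J)/5$, so $\nabla(J^-)\ge\nabla(J)/4>0$. Thus $J^+$ is a proper suffix, and
\[ D(J^+)\ge\nabla(J^+)/b\ge\nabla(J)/(2b)>D(J)/2 . \]
Let $t\in J^+$ attain the maximum in $D(J^+)$. Then $\nabla_t>0$. The walk $\pi_t$ serves $J^-$, and its length there is at most $\varphi_t(\min J)\le D(J)$. By Lemma~\ref{lem:local}, every $u\in J^-$ satisfies
\[ f_{\sigma_J}(\pi_t(u))\ge(1-\lambda)\varphi_t(u)\ge(1-\lambda)D(J^+)>g\cdot\gamma D(J). \]
By~\eqref{eq:piece} and $D(J)\le D(I)$, Observation~\ref{obs:extend} applies with $\delta=\gamma D(J)$. It gives a moving ladder of length $\ell+1$ on $J^-$.

This ladder is good. Its scales are at least $\gamma D(J)\ge\gamma D(J^-)$. Its walks have total length at most $\tau(J)+D(J)\le\frac54D(J)$, whereas $\nabla(J^-)\ge bD(J)/4=a_{\ell+1}\cdot\frac54D(J)$.
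\end{proof}

\paragraph{Proof of Theorem~\ref{thm:wfa}.}
If $\nabla([T])>a_0D([T])$, then the empty moving ladder on $[T]$ is good. Lemma~\ref{lem:step} then produces a $g$-ladder of length $L+1$, which is impossible. So $\nabla([T])\le a_0D([T])$, and the theorem follows from~\eqref{eq:telescope} and~\eqref{eq:Dopt}. \qed

\section{Helly theorem for request sequences}
\label{sec:helly}

In this section the system is arbitrary. We show that a failure of the Helly property produces a long ladder. For the application we also need to know where this ladder lies. Call a ladder \emph{$r$-close} to a set $Y$ if its scales are at most $r$ and each of its points is within distance $r$ of some point of $Y$. Given $L$ and $g$, set
\begin{equation}\label{eq:constants}
 K=2g+3,\quad A=K(K+2),\quad \theta=gA+2,\quad H=2(2\theta L)^{L+1},\quad C=2H(K+1).
\end{equation}

\begin{theorem}\label{thm:helly}
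Let $r>0$, and let each position of $\sigma$ have a color in $[H]$. Suppose that for each $j\in[H]$ there is a point $y_j$ with $f_{\sigma-j}(y_j)\le r$, where $\sigma-j$ is $\sigma$ without the requests of color $j$. Then $f_\sigma(y_j)\le Cr$ for some $j$, or there is a $g$-ladder of length $L+1$ that is $Cr$-close to $\{y_1,\dots,y_H\}$.
\end{theorem}

\paragraph{High-level idea.}
We have $H$ short walks, and each request is missed by at most one of them. Consider a minimal window on which all of them are expensive to repair. If many are still very expensive on some short subwindow, minimality provides another walk that is cheap there. We repair this walk, use it as a rung, and continue in the subwindow. Otherwise, every short subwindow is very expensive for only a few walks. If such subwindows overlap a lot, they form a ladder. If they do not, some walk has so few of them that it is cheap to repair after all.

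\begin{proof}
Assume that $f_\sigma(y_j)>Cr$ for all $j$. Take a tour from $y_j$ of length less than $2r$ that serves $\sigma-j$. Letting it wait during the requests of color $j$ gives a walk $\pi_j$ on $[T]$ that has length less than $2r$ and stays within distance $r$ of $y_j$. For a window $J$ let
\[ F_j(J)=\max_{t\in J}f_{\sigma_J}(\pi_j(t)), \]
and let $F_j(\emptyset)=0$. Then $F_j$ is monotone under inclusion. If $J$ is a single time, then $F_j(J)>0$ for at most one $j$.

A \emph{clock} on a window $I$ is a strictly increasing function $\kappa:I\to\mathbb R$. In this proof $\tau(J)$ denotes the duration $\kappa(\max J)-\kappa(\min J)$ of a subwindow $J$. A walk is \emph{slow} if its length on every subwindow $J$ is at most $\tau(J)$.

Let $m_\ell=2(2\theta L)^{L+1-\ell}$. We proceed in stages $\ell=0,\dots,L+1$. In stage $\ell$ we have a window $I$, a clock with $\tau(I)\le2Hr$, a set $Q\subseteq[H]$ of size $m_\ell$, and a moving ladder of length $\ell$ on $I$, such that:
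\begin{enumerate}[(i)]
\item the walks $\pi_j$ for $j\in Q$ and the walks of the ladder are slow;
\item $F_j(I)>K\tau(I)$ for all $j\in Q$;
\item the scales of the ladder are at least $2\tau(I)$, and at all times it is $Cr$-close to $\{y_1,\dots,y_H\}$.
\end{enumerate}
In stage $0$ take $I=[T]$, $Q=[H]$ and the empty ladder. The clock is the total distance traveled so far by all $\pi_j$, perturbed slightly to be strictly increasing. Property (ii) holds because $F_j(I)>Cr-2r\ge 2HKr$. If we reach stage $L+1$, we are done.

Consider a stage $\ell\le L$. Replace $I$ by a minimal subwindow that satisfies (ii). This preserves (i) and (iii). Since $|Q|\ge2$, the window $I$ is not a single time, so $\tau(I)>0$. Let $\eta=\tau(I)/(K+2)$, and call $J\subseteq I$ \emph{short} if $\tau(J)\le\eta$. Write $m=m_{\ell+1}\ge2$.

\vspace{2mm}

\textit{Case 1: there are a short window $J$ and a set $Q'\subseteq Q$ of size $m$ with $F_j(J)>A\tau(J)$ for all $j\in Q'$.}
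Again $\tau(J)>0$. By the minimality of $I$, some $i\in Q$ has $F_i(J)\le K\tau(J)$. So there is a tour from $\pi_i(\min J)$ that serves $\sigma_J$ and has length at most $(K+1)\tau(J)\le\tau(I)$. Let $\rho$ be the corresponding walk on $J$. It stays within $\tau(I)/2$ of $\pi_i(\min J)$, and hence within $3\tau(I)/2$ of $\pi_i(t)$ for every $t\in I$. Therefore, for all $u\in J$,
\[ f_{\sigma_I}(\rho(u))\ge F_i(I)-3\tau(I)>(K-3)\tau(I)=g\cdot2\tau(I). \]
By Observation~\ref{obs:extend}, putting $(\rho,\sigma_I,2\tau(I))$ in front gives a moving ladder of length $\ell+1$ on $J$. The new scale is at most $4Hr\le Cr$, and $\rho$ stays within $r+Hr\le Cr$ of $y_i$.

Add the distance traveled by $\rho$ to the clock on $J$, so that $\rho$ becomes slow. The new duration is $\tau'(J)\le(K+2)\tau(J)\le\tau(I)$, which gives (iii). For $j\in Q'$ we have $F_j(J)>A\tau(J)\ge K\tau'(J)$, which gives (ii). We enter stage $\ell+1$ with $J$ and $Q'$.

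\vspace{2mm}

\textit{Case 2: for every short window $J$, fewer than $m$ indices $j\in Q$ have $F_j(J)>A\tau(J)$.}
We find the whole ladder directly, by a dyadic stopping argument. Cover $\kappa(I)$ by $K+3$ consecutive half-open intervals of length $\eta$. Call these intervals, and all intervals obtained from them by repeated halving, \emph{dyadic}. For a dyadic $\Delta$, the set $J(\Delta)=\{t\in I:\kappa(t)\in\Delta\}$ is either empty or a short window of duration at most $|\Delta|$. Call $\Delta$ \emph{heavy for $j$} if $F_j(J(\Delta))>\theta|\Delta|$. Let $B_j$ be the union of the intervals that are heavy for $j$, and let $|B_j|$ be its measure.

We claim that $|B_j|>\tau(I)/\theta$ for every $j\in Q$. Suppose not. Then $|B_j|<\eta$, so every maximal heavy interval $\Delta$ has a dyadic parent, which is not heavy. By monotonicity, $F_j(J(\Delta))\le2\theta|\Delta|$. If $\kappa(t)\notin B_j$, then $F_j(\{t\})\le\theta|\Delta|$ for arbitrarily small $\Delta$, so $F_j(\{t\})=0$. These single times and the windows of the maximal heavy intervals partition $I$. Observation~\ref{obs:f}(c) gives
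\[ F_j(I)\le2\tau(I)+2\theta|B_j|\le4\tau(I), \]
which contradicts (ii) because $K\ge5$.

As $|Q|=2\theta Lm$, the claim gives $\sum_{j\in Q}|B_j|>2Lm\,\tau(I)$. All the $B_j$ lie in an interval of length $(K+3)\eta\le2\tau(I)$. Hence some real number $p$ lies in more than $Lm$ of them. For each such $j$, fix an interval $\Delta_j\ni p$ that is heavy for $j$.

Now repeat the following $L+1$ times. Among the remaining indices, select one, $j$, with the shortest $\Delta_j$, and discard every $j'$ with $F_{j'}(J(\Delta_j))>A|\Delta_j|$. This discards $j$ itself, and fewer than $m$ indices in total, so all rounds can be carried out. Let $j_1,\dots,j_{L+1}$ be the selected indices and let $J_i=J(\Delta_{j_i})$. Dyadic intervals with a common point are nested, so $\emptyset\ne J_1\subseteq\dots\subseteq J_{L+1}$. Fix $t\in J_1$ and consider the rungs
\[ \big(\pi_{j_i}(t),\ \sigma_{J_i},\ A|\Delta_{j_i}|\big),\qquad i=1,\dots,L+1 . \]
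For $i<i'$, the index $j_{i'}$ survived round $i$, so $f_{\sigma_{J_i}}(\pi_{j_{i'}}(t))\le A|\Delta_{j_i}|$. Since $\pi_{j_i}$ is slow,
\[ f_{\sigma_{J_i}}(\pi_{j_i}(t))\ge F_{j_i}(J_i)-2|\Delta_{j_i}|>gA|\Delta_{j_i}|. \]
So the rungs form a $g$-ladder. Its scales are at most $A\eta=K\tau(I)\le Cr$, and its $i$th point is within $r$ of $y_{j_i}$.
\end{proof}

As with the classical Helly theorem, induction extends this to any number of colors. For a set $\Gamma$ of colors, let $\sigma|\Gamma$ be the subsequence of requests whose color is in $\Gamma$.

\begin{corol}\label{cor:helly}
Let $r>0$, let $Y$ be a set of points, and color the positions of $\sigma$ with $n$ colors. Suppose that for every set $\Gamma$ of at most $H$ colors, some $y\in Y$ has $f_{\sigma|\Gamma}(y)\le r$. Then $f_\sigma(y)\le C^nr$ for some $y\in Y$, or there is a $g$-ladder of length $L+1$ that is $C^nr$-close to $Y$.
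\end{corol}
\begin{proof}
Assume there is no such ladder. We show by induction on $|\Gamma|$ that some $y\in Y$ has $f_{\sigma|\Gamma}(y)\le C^{|\Gamma|}r$. For $|\Gamma|\le H$ this follows from the hypothesis. Otherwise, split $\Gamma$ into $H$ nonempty classes. After deleting any one class, the rest has cost at most $C^{|\Gamma|-1}r$ at some point of $Y$. Apply Theorem~\ref{thm:helly} to $\sigma|\Gamma$, with the classes as colors.
\end{proof}

\section{Unions and sums of bounded systems}
\label{sec:closure}

We now prove Theorems~\ref{thm:closure} and~\ref{thm:server}. Fix an $(L,g)$-bounded system $\cP$ on $X$, and let $h=L+1$.

\paragraph{High-level idea.}
To serve a union of $k$ requests, one has to select one of them. Consider a long ladder in the $k$-fold union. If all points after $x_i$ served $\sigma_i$ with the same selections, we would have a ladder in $\cP$. To make several points agree, we treat a tuple of them as a single point of a new system and apply the Helly theorem there. This seems circular, as it needs a bound on ladders in the new system. However, we need the bound only near our tuples, and each of these already contains a rung of $\cP$. Every further passage to tuples adds a rung, so the recursion stops after $h$ levels.

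\paragraph{Systems of tuples.}
For $s\ge1$, let $\cU_s$ be the following system on $X^s$, where distances add over the components. A request is given by $k$ requests $R^1,\dots,R^k$ of $\cP$. It is satisfied by $z=(z^1,\dots,z^s)$ if a single $R^c$ contains all components of $z$. So $\cU_1$ is the $k$-fold union of $\cP$, and a request sequence of one $\cU_s$ can be read in any other.

A \emph{selection} $\alpha$ of such a sequence $\sigma$ picks one of the $k$ sets at each position, and is thus a request sequence of $\cP$. Writing $f_\alpha(z)=\sum_{a=1}^sf_\alpha(z^a)$, we have
\[ f_\sigma(z)=\min\{f_\alpha(z):\alpha\text{ is a selection of }\sigma\}. \]

For $0\le n\le h$ let $g_n=3^{h-n}g$. Call a tuple $z$ \emph{$(n,\Lambda)$-deep} if $\cP$ has a $g_n$-ladder of length $n$ whose points are components of $z$ and whose scales are at least $\Lambda$. Every tuple is $(0,\Lambda)$-deep, and no tuple is $(h,\Lambda)$-deep. The key result is the following.

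\begin{lemma}\label{lem:deep}
For each $n\in\{0,\dots,h\}$ there are positive integers $N_n$ and $G_n$, depending only on $n,k,L,g$, with the following property. If a $G_n$-ladder in $\cU_{h^n}$ has largest scale $\delta$ and all its points are $(n,G_n\delta)$-deep, then its length is at most $N_n$.
\end{lemma}
\begin{proof}
We use downward induction on $n$. For $n=h$ we can take $N_h=G_h=1$.

Let $n<h$, and write $s=h^n$, $N=N_{n+1}$ and $G=G_{n+1}$. Let $H$ and $C$ be given by~\eqref{eq:constants} with $(N,G)$ in place of $(L,g)$. Set
\begin{equation}\label{eq:recursion}
 M=hk^H,\qquad E=h\,C^{k^M},\qquad B=2hM^h,\qquad N_n=B^h,\qquad G_n=2s^2g_n^2\,GE .
\end{equation}
Suppose that $(z_i,\sigma_i,\delta_i)$ is a $G_n$-ladder in $\cU_s$ with more than $N_n$ rungs and largest scale $\delta$, and that every $z_i$ is $(n,G_n\delta)$-deep. We derive a contradiction.

Call a set $Q$ of indices larger than $i$ \emph{$i$-compatible} if a single selection $\alpha$ of $\sigma_i$ has $f_\alpha(z_j)\le E\delta_i$ for all $j\in Q$. Subsets of compatible sets are compatible.

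\begin{claim}\label{cl:compatible}
Every set $V$ of $M$ indices larger than $i$ has an $i$-compatible subset of size $h$.
\end{claim}
\begin{proof}
For $j\in V$, fix a selection $\alpha_j$ of $\sigma_i$ with $f_{\alpha_j}(z_j)\le\delta_i$. Color each position of $\sigma_i$ by the vector in $[k]^V$ that lists the choices of all $\alpha_j$ at this position. There are $k^M$ colors. For an $h$-element set $Q\subseteq V$, let $z_Q\in X^{hs}$ be the concatenation of the $z_j$ with $j\in Q$. Let $Y$ be the set of all these $z_Q$.

Consider a set $\Gamma$ of at most $H$ colors. As $M=hk^H$, there is an $h$-element set $Q\subseteq V$ on which every vector in $\Gamma$ is constant. The selections $\alpha_j$ with $j\in Q$ then agree on $\sigma_i|\Gamma$, so $f_{\sigma_i|\Gamma}(z_Q)\le h\delta_i$ in $\cU_{hs}$. Apply Corollary~\ref{cor:helly} to $\cU_{hs}$ with $r=h\delta_i$. Its first alternative is that $f_{\sigma_i}(z_Q)\le E\delta_i$ for some $Q$, and then $Q$ is $i$-compatible. Its second alternative is a $G$-ladder of length $N+1$ that is $E\delta_i$-close to $Y$. The inductive hypothesis rules this out, once we show that every tuple within distance $E\delta_i$ of some $z_Q$ is $(n+1,GE\delta_i)$-deep.

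Take $j<j'$ in $Q$, and a selection $\beta$ of $\sigma_j$ with $f_\beta(z_{j'})\le\delta_j$. Since $f_\beta(z_j)\ge f_{\sigma_j}(z_j)>G_n\delta_j$, some component $x$ of $z_j$ has
\[ f_\beta(x)>G_n\delta_j/s\ge g_n\cdot2GE\delta_j . \]
The components of $z_{j'}$ carry a $g_n$-ladder of length $n$ with scales at least $G_n\delta\ge2GE\delta_j$. Putting the rung $(x,\beta,2GE\delta_j)$ in front of it gives a $g_n$-ladder of length $n+1$ on components of $z_Q$, with scales at least $2GE\delta_i$.

Now move each component by at most $E\delta_i$. Each tour cost changes by at most $2E\delta_i$, which is at most the smallest scale. So for a rung of scale $\delta'$, the cheap costs are now at most $2\delta'$, and the expensive cost is more than $(g_n-1)\delta'\ge g_{n+1}\cdot2\delta'$. Here we used $g_n=3g_{n+1}\ge3$. After doubling the scales we have a $g_{n+1}$-ladder, as required.
\end{proof}

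Next, we find one selection that works for a constant fraction of the later points.

\begin{claim}\label{cl:popular}
Let $V$ be a set of at least $M$ indices larger than $i$. Some selection $\alpha$ of $\sigma_i$ has $f_\alpha(z_j)\le sgE\delta_i$ for at least $|V|/(hM^h)$ indices $j\in V$.
\end{claim}
\begin{proof}
For each $i$-compatible $Q\subseteq V$, including the empty set, fix a selection $\alpha_Q$ that witnesses this. Let $U(Q)=\{j\in V:f_{\alpha_Q}(z_j)\le sgE\delta_i\}$, and let $u$ be the largest size of a set $U(Q)$.

Consider an $i$-compatible set $\{j_1<\dots<j_h\}\subseteq V$, and let $Q_a=\{j_{a+1},\dots,j_h\}$. Then $j_a\in U(Q_a)$ for some $a\in[h]$. Indeed, otherwise each $z_{j_a}$ has a component $x_a$ with $f_{\alpha_{Q_a}}(x_a)>gE\delta_i$, and the rungs $(x_a,\alpha_{Q_a},E\delta_i)$ form a $g$-ladder of length $h$ in $\cP$. Choosing first $a$, then the indices other than $j_a$, and then $j_a$, we see that $V$ has at most $h|V|^{h-1}u$ compatible subsets of size $h$.

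On the other hand, averaging Claim~\ref{cl:compatible} over the $M$-element subsets of $V$ shows that their number is at least $\binom{|V|}{h}/\binom Mh\ge(|V|/M)^h$. Hence $u\ge|V|/(hM^h)$.
\end{proof}

Let $V_0$ be the set of all indices, so $|V_0|\ge B^h$. For $a=1,\dots,h$, let $i_a=\min V_{a-1}$ and apply Claim~\ref{cl:popular} to $i_a$ and $V_{a-1}\setminus\{i_a\}$. Inductively $|V_{a-1}|\ge B^{h-a+1}$, so this set has at least $|V_{a-1}|/2\ge M$ elements. We obtain a selection $\beta_a$ of $\sigma_{i_a}$ and a set $V_a\subseteq V_{a-1}\setminus\{i_a\}$ with $|V_a|\ge|V_{a-1}|/B$, such that
\[ f_{\beta_a}(z_j)\le sgE\delta_{i_a}\qquad\text{for all } j\in V_a . \]
Since $f_{\beta_a}(z_{i_a})>G_n\delta_{i_a}$, some component $x_a$ of $z_{i_a}$ has $f_{\beta_a}(x_a)>G_n\delta_{i_a}/s\ge g\cdot sgE\delta_{i_a}$. We have $i_1<\dots<i_h$, and $i_{a'}\in V_a$ for $a'>a$. So the rungs $(x_a,\beta_a,sgE\delta_{i_a})$ form a $g$-ladder of length $h=L+1$ in $\cP$, a contradiction.
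\end{proof}

\paragraph{Proof of Theorem~\ref{thm:closure}.}
(a) Lemma~\ref{lem:deep} with $n=0$ says that $\cU_1$ is $(N_0,G_0)$-bounded. To estimate these numbers, let $Z_n=\max\{N_n,G_n,k,3^hg,h^h\}$. In step $n$, the values $H$ and $C$ are at most $\tow_1(Z_{n+1}^{O(1)})$. By~\eqref{eq:recursion}, $Z_n\le\tow_4(Z_{n+1}^{O(1)})$. There are $h$ steps, so $Z_0\le\tow_{O(L)}(kg)$.

(b) Let $L=\sum_cL_c\ge k$. By Lemma~\ref{lem:examples}(b), the product of the systems is $(L,kg)$-bounded. Every request of the sum is a union of $k$ requests of the product, so every ladder in the sum is a ladder in the $k$-fold union of the product. Part (a) gives the bound $\tow_{O(L)}(k^2g)\le\tow_{O(L)}(g)$. \qed

\paragraph{Proof of Theorem~\ref{thm:server}.}
By Lemma~\ref{lem:examples}(a), generalized $k$-server is a sum of $k$ systems that are $(2,3)$-bounded. By Theorem~\ref{thm:closure}(b), it is $(L',g')$-bounded with $L',g'\le\tow_{O(k)}(1)$. Theorem~\ref{thm:wfa} then bounds the ratio by $\frac1\lambda\big(\frac2{1-\lambda}\big)^{p}$, where $p=1+(L'+1)\log_2(50g')\le\tow_{O(k)}(1)$. \qed

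\vspace{2mm}

The same proof applies if each request offers every server a choice of up to $w$ points. Such a request is a union of $kw$ requests of the same product, so for fixed $\lambda$ the ratio is at most $\tow_{O(k)}(w)$.

{\small
\begin{thebibliography}{10}

\bibitem{ABB23}
F.~Abbasi, S.~Banerjee, J.~Byrka, P.~Chalermsook, A.~Gadekar, K.~Khodamoradi, D.~Marx, R.~Sharma, and J.~Spoerhase.
\newblock Parameterized approximation schemes for clustering with general norm objectives.
\newblock In {\em FOCS}, 2023.

\bibitem{BEK17}
N.~Bansal, M.~Eli\'a\v{s}, and G.~Koumoutsos.
\newblock Weighted $k$-server bounds via combinatorial dichotomies.
\newblock In {\em FOCS}, 2017.

\bibitem{BEKN18}
N.~Bansal, M.~Eli\'a\v{s}, G.~Koumoutsos, and J.~Nederlof.
\newblock Competitive algorithms for generalized $k$-server in uniform metrics.
\newblock In {\em SODA}, 2018. arXiv:1707.04519.

\bibitem{BJS19}
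M.~Bienkowski, {\L}.~Je\.z, and P.~Schmidt.
\newblock Slaying hydrae: Improved bounds for generalized $k$-server in uniform metrics.
\newblock In {\em ISAAC}, 2019.

\bibitem{BMC25}
A.~Bijoy, A.~Mondal, and A.~Chiplunkar.
\newblock Weighted $k$-server admits an exponentially competitive algorithm.
\newblock arXiv:2507.12130, 2025.

\bibitem{Bur96}
W.~R. Burley.
\newblock Traversing layered graphs using the work function algorithm.
\newblock {\em J. Algorithms}, 20(3):479--511, 1996.

\bibitem{CL91}
M.~Chrobak and L.~L. Larmore.
\newblock The server problem and on-line games.
\newblock In {\em On-Line Algorithms}, volume~7 of DIMACS Series in Discrete Mathematics and Theoretical Computer Science, 1991.

\bibitem{CKZ26}
C.~Coester, E.~Koutsoupias, and M.~Zbysi\'nski.
\newblock The $k$-server conjecture is true.
\newblock arXiv:2609.15979, 2026.

\bibitem{CT26}
C.~Coester and A.~Tudose.
\newblock Chasing small sets optimally against adaptive adversaries.
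\newblock arXiv:2605.10927, 2026.

\bibitem{FPST19}
G.~Fabia\'nski, M.~Pilipczuk, S.~Siebertz, and S.~Toru\'nczyk.
\newblock Progressive algorithms for domination and independence.
\newblock In {\em STACS}, 2019.

\bibitem{FFK98}
A.~Fiat, D.~P. Foster, H.~Karloff, Y.~Rabani, Y.~Ravid, and S.~Vishwanathan.
\newblock Competitive algorithms for layered graph traversal.
\newblock {\em SIAM J. Comput.}, 28(2):447--462, 1998.

\bibitem{FR94}
A.~Fiat and M.~Ricklin.
\newblock Competitive algorithms for the weighted server problem.
\newblock {\em Theor. Comput. Sci.}, 130(1):85--99, 1994.

\bibitem{Hwa26}
J.~Hwang.
\newblock Tight bounds for randomized generalized $k$-server on uniform metrics.
\newblock arXiv:2610.37192, 2026.

\bibitem{KP95}
E.~Koutsoupias and C.~H. Papadimitriou.
\newblock On the $k$-server conjecture.
\newblock {\em J. ACM}, 42(5):971--983, 1995.

\bibitem{KT04}
E.~Koutsoupias and D.~S. Taylor.
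\newblock The CNN problem and other $k$-server variants.
\newblock {\em Theor. Comput. Sci.}, 324(2-3):347--359, 2004.

\bibitem{MMS90}
M.~S. Manasse, L.~A. McGeoch, and D.~D. Sleator.
\newblock Competitive algorithms for server problems.
\newblock {\em J. Algorithms}, 11(2):208--230, 1990.

\bibitem{She90}
S.~Shelah.
\newblock {\em Classification Theory}.
\newblock North-Holland, second edition, 1990.

\bibitem{Sit14}
R.~Sitters.
\newblock The generalized work function algorithm is competitive for the generalized 2-server problem.
\newblock {\em SIAM J. Comput.}, 43(1):96--125, 2014.

\bibitem{SS06}
R.~Sitters and L.~Stougie.
\newblock The generalized two-server problem.
\newblock {\em J. ACM}, 53(3):437--458, 2006.

\end{thebibliography}
}

\appendix

\section{Lower Bounds}
\label{sec:lower}

\paragraph{Dependence on the ladder length.}
When requests are arbitrary sets of at most $w$ points, every deterministic algorithm has ratio at least $2^{w-2}$ on general metrics~\cite{FFK98}. These systems are $(w+1,3)$-bounded by Lemma~\ref{lem:examples}(a). So for fixed $g\ge3$, the best deterministic ratio achievable over all $(L,g)$-bounded systems is $2^{\Omega(L)}$. For fixed $\lambda$, Theorem~\ref{thm:wfa} matches this up to the base of the exponential.

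\paragraph{A converse on uniform metrics.}
Let all distances in $X$ be $1$. A \emph{chain} of length $n$ consists of requests $R_1,\dots,R_n$ and points $x_1,\dots,x_{n+1}$ with $x_i\notin R_i$ and $x_j\in R_i$ for $j>i$. Start at $x_1$ and issue these requests. After $R_i$, the work function equals $1$ on $R_1\cap\dots\cap R_i$ and is larger elsewhere. So $\WFA_\lambda$ may visit $x_2,\dots,x_{n+1}$ in turn and pay $n$, while the optimum pays $1$.

Conversely, consider a $3$-ladder of length $n+1$. For $i\le n$ we have $3\delta_i<f_{\sigma_i}(x_i)\le\delta_i+2$, so $\delta_i<1$. Hence $f_{\sigma_i}(x_j)=0$ for $j>i$, and some request of $\sigma_i$ misses $x_i$ but contains all later points. This is a chain of length $n$. Thus a system on a uniform metric is bounded if and only if $\WFA_\lambda$ has a finite ratio, without an additive term, over all starting points and all ways of breaking ties.

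\paragraph{Sums of competitive systems.}
Let $X=[n]$ with the line metric, where $n\ge2$, and let the requests be the intervals. Moving to the nearest point of the request is $1$-competitive, because each such move reduces the distance to the offline server by its own length. We show that the sum of two copies has deterministic ratio at least $n-1$.

Start on the diagonal, and let $(x,y)$ be the state of the algorithm. If $x>y$, request the pair $([1,y],[y+1,n])$, and act symmetrically if $x<y$. These requests are satisfied by all diagonal points. If $x=y$, request $([1,x-1],[x+1,n])$, replacing an empty interval by a copy of the other one. This request is satisfied by all diagonal points except $(x,x)$. The algorithm pays at least $1$ in each step.

Following the averaging argument of~\cite{MMS90}, keep $n-1$ offline solutions on distinct diagonal points, leaving free the one that the algorithm visited last. When the algorithm reaches another diagonal point, the solution located there moves to the free point. Apart from their initial moves, these solutions together pay no more than the algorithm. So one of them pays at most a $1/(n-1)$ fraction of its cost, plus a constant.

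\end{document}
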